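\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{fact}[thm]{Fact}
\newtheorem{cor}[thm]{Corollary}

\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\PMod}{PMod}
\DeclareMathOperator{\Homeo}{Homeo}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\Av}{Av}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\T}{\mathcal T}
\newcommand{\V}{\mathcal V}
\newcommand{\Mb}{\overline M}
\newcommand{\rs}{\rho_\star}
\newcommand{\p}[1]{\medskip\noindent{\bf #1}}

\begin{document}

\title{Injections between mapping class groups of spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that an injection of a finite index subgroup of the mapping class group of a sphere with $m\ge5$ punctures into that of a sphere with $n\le 2m-5$ punctures is induced, on an invariant subsurface, by a homeomorphism. The bound is optimal, and the case $n=m$ is a theorem of Bell--Margalit. For injections between the pure mapping class groups, with $m\ge 6$, no bound on $n$ is needed. For arbitrary finite index subgroups and $n\le m^{3/2}/12$, every injection is virtually induced, on an invariant subsurface, by a branched covering. The method is to realize the injection by a holomorphic map of moduli spaces.
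\end{abstract}

\maketitle

\section{Introduction}

We study the ways in which a finite index subgroup of the mapping class group of the $m$-times punctured sphere $S_m$ can embed in the mapping class group of a sphere with more punctures.

Let $\Mod(S_m)=\pi_0(\Homeo(S_m))$, and let $\PMod(S_m)$ be the subgroup that preserves the orientation and fixes every puncture. A \emph{subsurface} of $S_n$ is a component of the complement of a possibly empty multicurve, taken up to isotopy. It is again a punctured sphere.

Bell--Margalit proved that, for $m\ge5$, an injection of a finite index subgroup of $\Mod(S_m)$ into $\Mod(S_m)$ is conjugation by a unique element \cite[Theorem 1]{bm}. Our main theorem determines how many punctures can be added to the target before this rigidity is lost.

\begin{thm}\label{main}
Let $m\ge5$ and $n\le 2m-5$. Let $G$ be a finite index subgroup of $\Mod(S_m)$, and let $\rho:G\to\Mod(S_n)$ be an injective homomorphism. Then there is a unique pair consisting of a $\rho(G)$-invariant subsurface $W$ and an isotopy class of homeomorphisms $f:S_m\to W$ such that
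\[ \rho(g)|_W=fgf^{-1}\qquad\text{for all } g\in G. \]
For every $m\ge5$, there is an injection with $n=2m-4$ for which no such pair exists.
\end{thm}

The restriction to $W$ is unavoidable. The group $\PMod(S_m)$ has nonabelian free quotients, and these can be made to act arbitrarily on the disks of $S_n-W$.

When both groups are pure, the bound on $n$ disappears.

\begin{thm}\label{pure}
Let $m\ge6$ and let $n$ be arbitrary. If $\rho:\PMod(S_m)\to\PMod(S_n)$ is an injective homomorphism, then there are an invariant subsurface $W$ and a homeomorphism $f:S_m\to W$ with $\rho(g)|_W=fgf^{-1}$ for all $g$.
\end{thm}

The example with $n=2m-4$ comes from a double branched covering. Our third theorem says that, for large $m$, branched coverings account for all injections well beyond this threshold.

\begin{thm}\label{cover}
Let $m\ge5$ and $n\le m^{3/2}/12$. Let $G$ be a finite index subgroup of $\Mod(S_m)$, and let $\rho:G\to\Mod(S_n)$ be an injective homomorphism. Then there are a finite index subgroup $G_0<G$, a $\rho(G_0)$-invariant subsurface $W$ on which $G_0$ acts faithfully, and a branched covering $p:\overline W\to\overline S_m$ of the closed spheres, with the following properties.
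\begin{enumerate}
\item The punctures of $W$ and the critical points of $p$ map to punctures of $S_m$.
\item For each $g\in G_0$, the class $\rho(g)|_W$ is represented by a lift under $p$ of a representative of $g$.
\end{enumerate}
\end{thm}

One would like to remove the bound on $n$ from Theorem~\ref{cover} for large $m$. We have not been able to do so: our proof needs the degree of $p$ to be small compared with $m$.

The argument of Bell--Margalit, which follows Ivanov, recognizes Dehn twists by means of abelian subgroups of maximal rank. This is not available when $n>m$, and we translate the problem into one about the moduli space $M_{0,n}$ instead. Call a homomorphism to $\PMod(S_n)$ \emph{irreducible} if its image fixes no curve, and let $\T_m$ be the Teichm\"uller space of $S_m$. All three theorems are derived from the following statement.

\begin{thm}\label{holo}
Let $m\ge6$ and let $G$ be a finite index subgroup of $\PMod(S_m)$. Every irreducible injection $G\to\PMod(S_n)$ is induced by a holomorphic or antiholomorphic map $\T_m/G\to M_{0,n}$.
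\end{thm}

The analysis behind Theorem~\ref{holo} is due to Daskalopoulos--Mese \cite{dm}, building on work of Siu and Jost--Yau. What we verify is their finite energy hypothesis.

For finite index subgroups, Shackleton extended the Bell--Margalit theorem to pairs of surfaces in which the target has complexity at most that of the source \cite{sh}, and Katayama--Kuno determined which mapping class groups virtually contain a given braid group \cite{kk}. We know of no earlier classification for arbitrary finite index subgroups with $n>m$.

More is known for the full groups. After work of Bell--Margalit \cite{bm0} and Castel \cite{cas}, Chen--Kordek--Margalit classified the homomorphisms of braid groups $B_k\to B_l$ for $k\ge5$ and $l\le 2k$ \cite{ckm}. De Pool--Huxford--Minahan--Schillewaert recently showed that for $k\ge5$ an irreducible homomorphism $B_k\to B_l$ with noncyclic image has $l=k$ \cite{dhms}. These arguments use braid relations and periodic elements, which are lost on passing to a pure subgroup.

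\p{Applications.} By Theorem~\ref{main}, if $m<n\le2m-5$, then no embedded copy in $\Mod(S_n)$ of a finite index subgroup of $\Mod(S_m)$ contains a pseudo-Anosov element. For instance, for $m\ge 6$ every virtual section of the forgetful map $\PMod(S_{m+1})\to\PMod(S_m)$ is reducible. See Chen--Salter \cite{cs} for related section problems.

We also obtain a statement about braid groups. Recall that $B_k$ modulo its center is a finite index subgroup of $\Mod(S_{k+1})$, and that the pure braid group $P_k$ is the product of its center with $\PMod(S_{k+1})$.

\begin{cor}\label{braid}
Suppose that either $k\ge4$, $l\le 2k-4$, and $\rho$ is an injection of a finite index subgroup of $B_k$ into $B_l$, or $k\ge5$ and $\rho$ is an injection $P_k\to P_l$. Then the image of $\rho$ preserves a subsurface of $S_{l+1}$, on which the action is conjugate by a homeomorphism to the usual action on $S_{k+1}$.
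\end{cor}

\section{Background}\label{bg}

\p{Curves.} Curves are simple, closed, essential, and taken up to isotopy. The Dehn twist about $c$ is $T_c$. A \emph{2-curve} bounds a disk with two punctures, and two 2-curves are \emph{adjacent} if their geometric intersection number is 2. A \emph{chain} is a sequence $a_1,\dots,a_{m-1}$ of 2-curves surrounding the consecutive edges of an embedded path through all punctures of $S_m$. The \emph{holes} of a subsurface are its punctures and its boundary curves.

Distinct curves of a multicurve induce distinct partitions of the punctures. So an element of $\PMod(S_n)$ that preserves a multicurve fixes each of its curves, and restricts to an element of the torsion free group $\PMod(W)$ on each complementary component $W$.

\p{Subgroups.} We use the following result of Ivanov \cite[Chapter 7]{iv}.

\begin{fact}\label{ivanov}
A noncyclic subgroup of $\PMod(S_n)$ that fixes no curve contains two independent pseudo-Anosov elements, and so does each of its nontrivial normal subgroups.
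\end{fact}

Such normal subgroups have trivial centralizer. Hence they are nonabelian, and any two of them intersect nontrivially.

\begin{lem}\label{comp}
Let $H$ have finite index in $\PMod(S_k)$, where $k\ge4$, and let $\tilde H\to H$ be a central extension, possibly the identity. Let $\tilde H\to\PMod(S_n)$ be an injection that sends the kernel of the extension to multitwists. Then $\tilde H$ preserves a subsurface $W$ on which it acts through an irreducible injection $H\to\PMod(W)$.
\end{lem}

\begin{proof}
Choose a maximal invariant multicurve containing the curves of these multitwists. The action on each complementary component factors through $H$ and is irreducible. The intersection of the kernels of these actions is abelian, since its preimage in $\tilde H$ embeds in a group of commuting multitwists. By Fact~\ref{ivanov}, one of the kernels is trivial.
\end{proof}

\p{Moduli spaces.} For $G$ of finite index in $\PMod(S_m)$, the quotient $X=\T_m/G$ is a finite unramified cover of $M_{0,m}$, and so it is quasiprojective. By the Bers embedding, $\T_m$ is a bounded domain. Since bounded holomorphic functions on a connected quasiprojective variety are constant, we have the following.

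\begin{fact}\label{liou}
The fundamental group of a connected subvariety of $X$ of positive dimension has nontrivial image in $G$.
\end{fact}

\p{Weights.} Let $m\ge6$ and let $\rho:G\to\PMod(S_n)$ be an irreducible injection. Comparing ranks of abelian subgroups gives $n\ge m$. We assume Theorem~\ref{holo} until Section~\ref{holosec}, where it is proved. After conjugating $\rho$ by a reflection if necessary, it is induced by a holomorphic map $F:X\to M_{0,n}$. The big Picard theorem, applied to cross ratios, shows that $F$ is algebraic.

The monodromy of an algebraic family over a punctured disk is a positive multitwist, whose exponents are the orders of contact with the boundary of $\Mb_{0,n}$. Thus for each curve $c$ there are a nonempty multicurve $\rs(c)$ and positive rational \emph{weights} $w(c,e)$ such that
\[ \rho(T_c^N)=\prod_{e\in\rs(c)}T_e^{\,Nw(c,e)}\qquad\text{whenever } T_c^N\in G. \]
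Only finitely many weights occur, as $G$ has finitely many orbits of curves. Since $\rho$ is injective, two curves intersect if and only if their images under $\rs$ do.

\section{Subgroups of $\Mod(S_m)$}\label{sub}

Let $\rho:G\to\PMod(S_n)$ be an irreducible injection as above, with $m\ge6$. Our goal is to show that $n=m$ under the hypotheses of Theorem~\ref{main} or Theorem~\ref{pure}.

\p{An averaged lantern relation.} Let $e$ be a curve in $S_n$ whose sides have $l$ and $l'$ punctures. Its stabilizer in $\PMod(S_n)$ is the quotient of $P_l\times P_{l'}$ that identifies the two full twists. Dividing the exponent sums by $l(l-1)$ and $l'(l'-1)$ and adding, we get a homomorphism $\phi_e:\Stab(e)\to\R$. We have $\phi_e(T_e)=1$, and
\[ \phi_e(T_{e'})=\tbinom s2\big/\tbinom l2 \]
if $e'$ surrounds $s$ of the $l$ punctures on one side of $e$.

If $\phi:\Stab(e)\to\R$ is a homomorphism and $\rs(b)$ does not cross $e$, write $\phi(b)=\sum_{e'}w(b,e')\phi(T_{e'})$.

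Let $\Delta\subset S_m$ be a disk with $k$ punctures, and let $H<G$ be a normal subgroup of finite index in its braid group $B_k$. The \emph{average} $\Av_\Delta$ of an $H$-invariant function on the 2-curves of $\Delta$ is its mean over the curves $g(b_0)$, for $g\in B_k/H$. This does not depend on $H$ or on the 2-curve $b_0$, and every $H$-orbit of 2-curves in $\Delta$ contributes to it.

\begin{lem}[Lantern]\label{lantern}
Let the curve $c$ bound a disk $\Delta$ with $k$ punctures, let $e\in\rs(c)$, and let $\phi:\Stab(e)\to\R$ be a homomorphism. Then $\phi(c)=\binom k2\Av_\Delta\phi(b)$.
\end{lem}

\begin{proof}
The group $\rho(H)$ fixes $e$. The average of the $B_k$-conjugates of $\phi\circ\rho|_H$ lies in $H^1(H;\R)^{B_k}=H^1(B_k;\R)$, so it is a multiple of the exponent sum. The central element $T_c$ has exponent sum $k(k-1)$, and the twist about a 2-curve has exponent sum 2.
\end{proof}

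Call a 2-curve $c$ \emph{thin} if $\rs(c)$ is a single 2-curve, and \emph{thick} otherwise. When $\rs(c)$ is a single curve, write $w(c)$ for its weight.

\begin{lem}[Thin curves]\label{thin}
Suppose that $c$ and all 2-curves disjoint from $c$ are thin, and let $\Delta$ be the larger side of $c$. Then
\[ \tbinom{n-2}2\,w(c)=\tbinom{m-2}2\Av_\Delta w(b). \]
In particular, if every 2-curve is thin, then $n=m$.
\end{lem}

\begin{proof}
Let $e=\rs(c)$. For a 2-curve $b$ in $\Delta$, injectivity gives $\rs(b)\ne e$, so $\phi_e(b)=w(b)/\binom{n-2}2$. Now apply Lemma~\ref{lantern}. For the last statement, take $c$ of maximal weight.
\end{proof}

\p{Chains.} Given a chain $a_1,\dots,a_{m-1}$, let $\mathcal G$ be the graph whose vertices are the pairs $(i,e)$ with $e\in\rs(a_i)$, two vertices being joined when their curves intersect. The weight of $(i,e)$ is $w(a_i,e)$.

\begin{lem}[Chains]\label{chain}
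If $\mathcal G$ contains an embedded path with $m-1$ vertices, all of weight at least 1, then $a_{m-1}$ is thin.
\end{lem}

\begin{proof}
Choose $N$ so that every $T_{a_i}^N$ lies in $G$, and let
\[ g=\prod_{i\text{ odd}}T_{a_i}^N\prod_{i\text{ even}}T_{a_i}^{-N}. \]
By Thurston's construction \cite{th}, $g$ is pseudo-Anosov, and its stretch factor satisfies $\lambda+\lambda^{-1}=2+N^2\mu^2$. Here $\mu$ is the spectral radius of twice the adjacency matrix of a path with $m-1$ vertices.

Let $\mathcal G_0$ be the component of $\mathcal G$ containing the given path. By the same construction, $\rho(g)$ is pseudo-Anosov on the subsurface filled by the curves of $\mathcal G_0$. Its stretch factor $\lambda'$ is given by the same formula, with $\mu$ replaced by the spectral radius $\mu'$ of the matrix
\[ \Bigl(\sqrt{w(a_i,e)\,w(a_j,e')}\;i(e,e')\Bigr)_{(i,e),(j,e')\in\mathcal G_0}. \]
By Perron--Frobenius, $\mu'\ge\mu$, and equality forces $\mathcal G_0$ to be the given path, with all of its nonzero intersection numbers equal to 2.

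The lift $\T_m\to\T_n$ of $F$ does not increase Teichm\"uller distance, by Royden's theorem. So $\rho(g)$ moves the image of a point on the axis of $g$ a distance at most $\log\lambda$. The translation length of $\rho(g)$ is at least $\log\lambda'\ge\log\lambda$. Therefore $\mu'=\mu$, and this translation length is positive and attained. By Bers \cite{bers}, $\rho(g)$ is pseudo-Anosov on all of $S_n$. Hence $\mathcal G=\mathcal G_0$, and its curves fill $S_n$.

We conclude that each $\rs(a_i)$ is a single curve $e_i$, with $i(e_i,e_{i+1})=2$. The curves $e_1,\dots,e_{m-3}$ lie on one side of $e_{m-1}$. The other side is cut into two regions by a single arc of $e_{m-2}$, and each region has at most one puncture. So $e_{m-1}$ is a 2-curve.
\end{proof}

\begin{prop}\label{pureprop}
If $G=\PMod(S_m)$, then $n=m$.
\end{prop}

\begin{proof}
All weights are positive integers. Every 2-curve is the last curve of a chain, so by Lemmas~\ref{thin} and~\ref{chain} it suffices to find, for each chain, an embedded path in $\mathcal G$ with $m-1$ vertices. Edges of $\mathcal G$ change the index $i$ by one. It is thus enough to find a component that contains vertices of index $1$ and of index $m-1$.

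Suppose there is none. Twists belonging to different components of $\mathcal G$ commute. So for every $g$ in the group generated by the $T_{a_i}$, the elements $\rho(gT_{a_1}g^{-1})$ and $\rho(T_{a_{m-1}})$ commute, and hence $i(g(a_1),a_{m-1})=0$. This is false when $g$ is a high power of a pseudo-Anosov element.
\end{proof}

\begin{prop}\label{mainprop}
If $n\le2m-5$, then $n=m$.
\end{prop}

\begin{proof}
We use induction on $m$, noting that for $m=5$ the statement follows from $n\ge m$. By Lemma~\ref{thin}, it suffices to show that there are no thick curves.

Let $c$ be thick. Apply Lemma~\ref{comp} to the stabilizer of $c$ in $G$, which is a central extension of a finite index subgroup of $\PMod(S_{m-1})$. We obtain a subsurface $W_c$ in the complement of $\rs(c)$. As $c$ is thick, $W_c$ has at most $n-2\le2(m-1)-5$ holes. By induction it has $m-1$ holes. By the Bell--Margalit theorem, the action on $W_c$ is induced by a homeomorphism $f_c$ from the larger side of $c$ to $W_c$. Consequently, if $b$ is a curve in that side, then $f_c(b)$ is the only curve of $\rs(b)$ that is essential in $W_c$, and it has weight 1.

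\emph{Step 1: no two thick curves are disjoint.} Otherwise there is a chain in which $c=a_1$ and $c'=a_{m-1}$ are thick. Let $Y$ be the subsurface between $c$ and $c'$. It has $m-2\ge4$ holes and contains $a_3$. Put $V=f_c(Y)$ and $V'=f_{c'}(Y)$. If $V=V'$, then $f_c(a_3)=f_{c'}(a_3)$. The curves
\[ f_{c'}(a_1),\ f_{c'}(a_2),\ f_c(a_3),\ \dots,\ f_c(a_{m-1}) \]
then form a path as in Lemma~\ref{chain}, contradicting the thickness of $c'$.

So $V\ne V'$. Choose $g\in G$ supported on $Y$ and pseudo-Anosov there. Both $V$ and $V'$ are pseudo-Anosov components of $\rho(g)$. This element preserves $W_c$, where its only such component is $V$. Thus $V'$ is disjoint from $W_c$. Their Euler characteristics satisfy
\[ |\chi(W_c)|+|\chi(V')|=(m-3)+(m-4)\ge n-2=|\chi(S_n)|, \]
so $W_c$ and $V'$ are the two sides of a single curve $e$, and $W_c$ contains $m-2$ punctures. No curve of $\rs(c)$ is essential in $W_c$ or in $V'$. Hence $\rs(c)=e=f_{c'}(c)$, and $\phi_e(c)=1$.

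For each 2-curve $b$ in the larger side of $c$, the curve $f_c(b)$ contributes at least $1/\binom{m-2}2$ to $\phi_e(b)$. For $b=a_3$, the curve $f_{c'}(a_3)$ makes a further positive contribution. Lemma~\ref{lantern} gives $\phi_e(c)>1$, a contradiction.

\emph{Step 2: if $c$ is thick, then $n>m$, and $\rs(c)$ is a single curve of weight 1.} Let $b$ be a 2-curve in the larger side of $c$. By Step 1 it is thin, so $\rs(b)=f_c(b)$ is a 2-curve of weight 1. It separates two holes of $W_c$ from the other $m-3\ge3$, and so these two holes are punctures. Letting $b$ vary, we see that $W_c$ has $m-2$ punctures and one boundary curve $e$, which corresponds to $c$. Let $D$ be the other side of $e$.

The stabilizer of $c$ preserves $e$, so the proof of Lemma~\ref{lantern} applies to every homomorphism $\Stab(e)\to\R$. Suppose that some curve of $\rs(c)$ is essential in $D$, and let $e'$ be an outermost one. Choose punctures $x,y$ inside $e'$ and a puncture $z$ of $D$ outside $e'$. The difference of linking numbers $\mathrm{lk}_{xy}-\mathrm{lk}_{xz}$ on the pure braid group of $D$ defines a homomorphism $\phi$ on $\Stab(e)$ that kills $T_e$ and everything supported in $W_c$. Then $\phi(b)=0$ for all $b$ as above, while $\phi(c)>0$. This is a contradiction.

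Thus $\rs(c)=e$, and Lemma~\ref{lantern} for $\phi_e$ gives $w(c)=1$. Since $c$ is thick, the number $n-m+2$ of punctures in $D$ is at least 3.

\emph{Step 3: conclusion.} Suppose that a thick curve $c$ exists. Every 2-curve now has a single curve as its image. Its weight is 1 if it is thick or is disjoint from a thick curve. Any other 2-curve has less than the maximal weight, by Lemma~\ref{thin} and the inequality $n>m$. So all 2-curves have weight at most 1.

No two thick curves are adjacent. Indeed, they would be the last two curves of a chain, every curve of this chain would have weight 1, and Lemma~\ref{chain} would be contradicted.

Let $\Delta$ be a disk with three punctures that contains $c$, and now let $e=f_c(\partial\Delta)$. The side of $e$ containing $\rs(c)$ has $l=n-m+3\ge4$ punctures. Every 2-curve $b\neq c$ in $\Delta$ intersects $c$, so $\rs(b)$ is essential in that side, as is $\rs(c)$. It follows that $\binom l2\phi_e(b)$ is at most $1$ if $b$ is thin, and at most $\binom{l-1}2$ if $b$ is thick. Among three mutually adjacent 2-curves in $\Delta$, at most one is thick. Averaging over the translates of such a triple, Lemma~\ref{lantern} gives
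\[ 1\le\phi_e(\partial\Delta)=3\Av_\Delta\phi_e(b)\le\frac{\binom{l-1}2+2}{\binom l2}<1. \]
This contradiction finishes the proof.
\end{proof}

We can now deduce the first two theorems.

\begin{proof}[Proof of Theorem~\ref{main}]
The group $G_0=G\cap\PMod(S_m)\cap\rho^{-1}(\PMod(S_n))$ is normal of finite index in $G$. Lemma~\ref{comp} provides a subsurface $W$, which has $m$ holes by Proposition~\ref{mainprop} (or by comparing ranks, if $m=5$). By the Bell--Margalit theorem, a unique $f:S_m\to W$ induces the action of $G_0$.

Any subsurface with this property is a pseudo-Anosov component of the image of a fixed pseudo-Anosov element of $G_0$. Two different ones would be disjoint, which would give $2(m-2)\le n-2$. So $W$ is unique, and therefore $\rho(G)$-invariant. For $g\in G$, the classes $g$ and $f^{-1}\rho(g)|_Wf$ induce the same automorphism of $G_0$, so they are equal.

For the last statement, take the double covering of the sphere branched at two punctures of $S_m$, and remove the preimages of the other $m-2$ punctures. This gives $S_{2m-4}$. Each element of $\PMod(S_m)$ has exactly one lift that fixes a chosen puncture. The resulting homomorphism $\PMod(S_m)\to\Mod(S_{2m-4})$ is injective by the Birman--Hilden theorem \cite{bh}. A pseudo-Anosov map lifts to a pseudo-Anosov map, because the lifted foliations have at least two prongs at each branch point. So no proper subsurface is invariant, while $2m-4\ne m$.
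\end{proof}

\begin{proof}[Proof of Theorem~\ref{pure}]
Combine Lemma~\ref{comp}, Proposition~\ref{pureprop}, and the Bell--Margalit theorem.
\end{proof}

\section{Subgroups of braid groups}

\begin{proof}[Proof of Corollary~\ref{braid}]
In the first case, let $G$ be the domain of $\rho$, and let $G_0$ consist of the elements of $G\cap P_k\cap\rho^{-1}(P_l)$ with exponent sum zero. This group is normal in $G$, and it maps isomorphically onto a finite index subgroup of $\PMod(S_{k+1})$. It has trivial center, so $\rho$ embeds it in $\PMod(S_{l+1})$. Since $l+1\le2(k+1)-5$, the proof of Theorem~\ref{main} applies with this choice of $G_0$.

In the second case, apply Theorem~\ref{pure} to the factor $\PMod(S_{k+1})$ of $P_k$. The image of the center of $P_k$ is pure and commutes with the image of this factor. It therefore preserves $W$ and acts trivially on it.
\end{proof}

\section{Injections from branched coverings}\label{covsec}

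In this section we prove Theorem~\ref{cover}. By Lemma~\ref{comp}, we may assume that $G<\PMod(S_m)$ and that $\rho:G\to\PMod(S_n)$ is an irreducible injection. As $m\le n\le m^{3/2}/12$, we have $m\ge144$, and we have the map $F:X\to M_{0,n}$ of Section~\ref{bg}. By Fact~\ref{liou} its fibers are finite, so $dF$ has generic rank $m-3$.

We first show that $F$ has large degree on certain curves. This forces some vector fields on $X$ to have lifts with few poles, and the covering is read off from these poles.

\subsection{Degrees}

Let $A$ be the set of punctures of $S_n$. Fixing three of them, we view $F$ as a family of distinct points $z_a\in\PP^1$, for $a\in A$, parameterized by $X$. For $A'\subset A$, let $\omega_{A'}$ be the relative dualizing sheaf, twisted by the marked points, of the universal curve $\Mb_{0,A'\cup\{*\}}\to\Mb_{0,A'}$.

We use the following standard facts \cite{acg,kap}. The bundle $\omega_{A'}$ is nef, has degree $|A'|-2$ on fibers, and equals the cotangent line at $*$. If $A'\subset A''$, then $\omega_{A''}-\omega_{A'}$ is an effective boundary divisor. The pushforward $\kappa$ of $\omega_A^2$ is the log canonical class of $\Mb_{0,n}$.

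Write $x_1,\dots,x_m$ for the marked points in the source, and $\partial_i=\partial/\partial x_i$. We use three covering families of rational curves in $\Mb_{0,m}$.
\begin{itemize}
\item On $C_k$, only $x_k$ moves.
\item On $\ell$, all $x_i$ are general linear functions of a parameter.
\item On $\ell_j$, we put $x_j=\infty$, and the other $x_i$ are general linear functions.
\end{itemize}
These curves meet the boundary only where exactly two points collide. Each pair containing $k$ collides once on $C_k$, each pair collides once on $\ell$, and each pair not containing $j$ collides once on $\ell_j$. Boundary divisors generate the Picard group, so numerically
\begin{equation}\label{num}
2\ell\equiv\sum_kC_k,\qquad \ell_i+\ell_j\equiv\sum_{k\ne i,j}C_k\quad(i\ne j).
\end{equation}

For a general member $C$ of one of these families, let $\kappa\cdot C$ be the degree of $\kappa$ on the completed preimage of $C$ in $X$, divided by the degree of $X\to M_{0,m}$. Similarly, let $\Gamma\subset X\times\PP^1$ be an irreducible hypersurface dominating $X$, other than the sections $z_a$ with $a\in A'$. Let $h_{A'}(\Gamma)\cdot C\ge0$ be the degree of $\omega_{A'}$ on the completed preimage of $C$ in $\Gamma$, divided by the degree of $\Gamma\to M_{0,m}$. Both quantities are intersection numbers of $C$ with pushforward divisor classes, so they respect \eqref{num}. The second does not decrease when $A'$ is enlarged.

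The next lemma is where injectivity is used quantitatively. Its proof is in the spirit of the $L^2$ approach of Napier--Ramachandran to Nori's weak Lefschetz theorem \cite{nr}.

\begin{lem}\label{poinc}
We have $\kappa\cdot C_k\ge(m-3)/2$, and hence $\kappa\cdot\ell\ge m(m-3)/4$.
\end{lem}

\begin{proof}
Let $\nu$ be the standard holomorphic volume form on the Bers domain $\T_n$. The sum of $|\gamma^*\nu|^2$ over $\gamma\in\PMod(S_n)$ defines a measure of finite mass on $M_{0,n}$. Take coordinates on $\Mb_{0,n}$ in which the boundary is $t_1\cdots t_s=0$. Apply the mean value inequality to each summand, on a polydisk with radius $|t_i|/2$ in the first $s$ coordinates and fixed radius in the others. We find that the density of the measure is $O(|t_1\cdots t_s|^{-2})$. That is, $\sum_\gamma\|\gamma^*\nu\|^2$ is bounded, where $\|\cdot\|$ is a smooth metric on $\kappa$ over $\Mb_{0,n}$.

Let $C\subset X$ be a component of the preimage of $C_k$. By the Birman exact sequence and the injectivity of $\rho$, the group $\pi_1(C)$ embeds in $\PMod(S_n)$. So $\nu$ pulls back to a nowhere vanishing section $\sigma$ of $\kappa$ on the universal cover $\mathbb D$ of $C$, and the sums of $\|\sigma\|^2$ over the $\pi_1(C)$-orbits are uniformly bounded.

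Let $\theta=\deg(\kappa|_{\overline C})/|\chi(C)|$, and suppose $\theta<1/2$. The class $\kappa-\theta(K_{\overline C}+\text{cusps})$ has degree zero. Hence $\kappa|_C$ has a metric $\|\cdot\|_\theta$ that is locally the $\theta$-th power of the hyperbolic metric on $K_C$, and that satisfies $\|\cdot\|_\theta^2\asymp|\log|t||^{2\theta}\|\cdot\|^2$ at each cusp. Since $2\theta<1$, the ratio of the two squared norms is integrable for hyperbolic area. Therefore $\|\sigma\|_\theta^2$ is integrable on $\mathbb D$. In a suitable trivialization, this says that
\[ \int_{\mathbb D}|\varphi(\zeta)|^2(1-|\zeta|^2)^{2\theta-2}\,|d\zeta|^2<\infty \]
for a nonzero holomorphic function $\varphi$. This is impossible, as $2\theta-2<-1$. So $\theta\ge1/2$. Finally, the interior of $C_k$ has Euler characteristic $-(m-3)$.
\end{proof}

\subsection{Lifts of vector fields}

A \emph{lift} of a tangent vector $\xi$ to $X$ is a field $\xi+v(z)\partial_z$ along the corresponding fiber of $X\times\PP^1$, with $v$ rational. Its \emph{poles relative to $A'$} are its poles, with multiplicity, as a section of the bundle of fields tangent to the sections $z_a$, for $a\in A'$. Thus its order of pole at $z_a$ is that of $(v-\xi z_a)/(z-z_a)$. If $A'$ is not specified, then $A'=A$.

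A nonzero vertical field has at least $|A'|-2$ poles, so a lift with fewer than $(|A'|-2)/2$ poles is unique. Also, $\xi$ has a lift with poles bounded by a divisor $R$ exactly when $dF(\xi)$ lies in the kernel of
\begin{equation}\label{support}
H^1(\PP^1,T(-A))\to H^1(\PP^1,T(R-A)).
\end{equation}
This kernel has dimension at most $\deg R$. In the language of Collino--Pirola and Gonz\'alez-Alonso, $R$ is a supporting divisor \cite{cp,ga}.

Along $\ell$, let $\xi=\sum_ix_i^3\partial_i$ and $q=2$. Along $\ell_j$, let $\xi=\sum_{i\ne j}x_i^2\partial_i$ and $q=1$. Modulo M\"obius transformations, the second field is the direction in which only $x_j$ moves. In either case $\xi$ is homogeneous of degree $q$ and tangent to the diagonals.

Let $C$ be the smooth completion of the preimage of $\ell$ or $\ell_j$ in $X$; it is irreducible by Bertini's theorem. Let $L$ be the pullback of $\mathcal O(q)$ to $C$. The log cotangent bundle of $\Mb_{0,A'}$ is generated by logarithmic differentials of cross ratios. Near a general point over a diagonal $s=0$, a cross ratio of the $z_a$ is a power of some $s^{1/N}$ times a unit, so its logarithmic derivative along $\xi$ is regular. Thus $\xi$ defines a map $\Omega_{\Mb_{0,A'}}(\log)|_C\to L$.

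Let $Z\to C$ be the minimal resolution of the pulled back universal curve, and put $\omega=\omega_{A'}$ and $\chi=|A'|-2$. We divide all intersection numbers on $Z$ by the degree of $C$ over the line. The next lemma is an instance of Reider's method \cite{rei}.

\begin{lem}\label{reider}
\begin{enumerate}
\item Suppose that $\xi$ has a lift over the generic point of $C$ with $r\le\chi/2$ poles relative to $A'$. If $R\subset Z$ is the closure of the polar divisor, then
\[ \Bigl(1-\frac{2r}\chi\Bigr)\,\omega\cdot R+\frac{r^2}{\chi^2}\,\omega^2\le qr. \]
\item If $\omega^2>2q\chi$, then there is such a lift, and it has $r\le q\chi^2/\omega^2$.
\end{enumerate}
\end{lem}

\begin{proof}
Push out the log cotangent sequence of the universal curve along $\xi$. This gives an extension $0\to L\to E\to\omega\to0$ of vector bundles on $Z$. Lifts of $\xi$ correspond to rational splittings, that is, to saturated line subsheaves of $E$ other than $L$. Such a subsheaf has the form $\omega(-R')$, where $R'$ is effective and its horizontal part is the polar divisor $R$.

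The quotient by $\omega(-R')$ is $L(R')$ tensored with the ideal of a finite subscheme. Hence $L\cdot\omega=c_2(E)\ge(\omega-R')\cdot(L+R')$, which says that
\[ \omega\cdot R'-R'^2\le qr. \]
The class $\chi R'-r\omega$ has degree zero on fibers, so its square is nonpositive by the Hodge index theorem. Eliminating $R'^2$ gives (1) with $R'$ in place of $R$. Since $\omega$ is nef, we may drop the vertical part of $R'$.

In (2) we have $c_1(E)^2-4c_2(E)=\omega^2-2q\chi>0$. Bogomolov's instability theorem \cite{bog} then gives a saturated line subsheaf $E_0\subset E$ such that $2E_0-c_1(E)$ has positive square and positive intersection with ample classes. This class has positive degree on fibers. So $E_0\ne L$, and the corresponding lift has $\chi-2r>0$. Now use (1).
\end{proof}

\subsection{The rational map}

Let $\hat X$ be the pullback of $X$ to the space of $m$ distinct ordered points of $\C$. Its function field $\Bbbk$ is a finite extension of $\C(x_1,\dots,x_m)$, and the $\partial_i$ are derivations of $\Bbbk$.

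\begin{prop}\label{map}
The field $\sum_i\partial_i/(y-x_i)$ has a lift $\V(y)$, defined over $\Bbbk(y)$, with $r\le m/17$ poles. There is a rational function $p\in\Bbbk(z)$, of degree $d$ with $1\le d\le r$, such that
\begin{equation}\label{loew}
\V(y)\,p=\frac1{y-p}.
\end{equation}
\end{prop}

\begin{proof}
The change of coordinate $x\mapsto1/(x-y)$ turns the given field into $\sum x_i^3\partial_i$. Take $A'=A$. On $\ell$, Lemma~\ref{poinc} gives $\omega^2\ge m(m-3)/4>4(n-2)$. So Lemma~\ref{reider} gives a lift whose number of poles is at most
\[ \frac{8n^2}{m(m-3)}\le\frac{m^2}{18(m-3)}\le\frac m{17}. \]
Such a lift therefore exists on a dense constructible subset of $\hat X\times\C$, and so over the algebraic closure of $\Bbbk(y)$. Being unique, it is defined over $\Bbbk(y)$. Write it as
\[ \V(y)=\sum_i\frac{\partial_i}{y-x_i}+v(z,y)\,\partial_z, \]
and let $R(y)$ be its polar divisor.

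We claim that
\begin{equation}\label{witt}
[\V(y),\V(y')]+\frac{\partial_y\V(y)+\partial_{y'}\V(y')}{y-y'}+\frac{2\,(\V(y')-\V(y))}{(y-y')^2}=0.
\end{equation}
The fields $\partial_x/(y-x)$ satisfy this identity by partial fractions; it is the commutation rule of the Witt algebra. So the left side is vertical. Its poles are bounded by $2R(y)+2R(y')$, and $4r<n-2$. This proves the claim.

Suppose that $R(y)$ is independent of $y$. As $y$ varies, the vectors $\sum\partial_i/(y-x_i)$ span the tangent space. By \eqref{support}, $dF$ then has rank at most $r<m-3$, which is false. So some component of the polar divisor involves both $y$ and $z$. Near a general point it is a graph $y=p(x,z)$, with $p_z\ne0$.

Near this point write $\V(y)=(y-p)^{-s}U$, where $s\ge1$ and $U$ is regular and nonzero. For general $y'$, the terms of order $(y-p)^{-s-1}$ in \eqref{witt} give
\[ -s\Bigl(\V(y')\,p+\frac1{p-y'}\Bigr)U=0. \]
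This is \eqref{loew}. Solving for $v$, we get
\[ v(z,y)=\frac1{p_z}\Bigl(\frac1{y-p}-\sum_i\frac{\partial_ip}{y-x_i}\Bigr). \]
Thus $p$ is the only pole, apart from the $x_i$, of a rational function of $y$ with coefficients in $\Bbbk(z)$. It follows that $p\in\Bbbk(z)$. Finally $p^{-1}(y)\subset R(y)$, so $d\le r$.
\end{proof}

Call the marked points $z_a$ and the critical points of $p$ \emph{special}, and call their images under $p$ the \emph{special values}. A special point is \emph{exotic} if its value is none of $x_1,\dots,x_m$. We must show that there are no exotic points. We first show that there are few.

If $z_a$ is not a pole of $\V(y)$ and $u=p(z_a)$ is finite, then restricting \eqref{loew} to $z_a$ gives $\sum_i\partial_iu/(y-x_i)=1/(y-u)$. So $u$ is one of the $x_i$. At most $r-d$ marked points are poles of $\V(y)$, and at most $d$ have value $\infty$. Hence at most $r$ marked points are exotic. Put
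\[ A_i=\{a\in A: p(z_a)=x_i\},\qquad A^*=\bigcup_iA_i. \]
Then $|A_i|\le r$ and $|A^*|\ge n-r\ge16r$.

Every derivation $\partial$ of $\overline\Bbbk$ over $\C$ has a lift $\tilde\partial$ that kills $p$. Near a point with value $u$, choose a coordinate $\zeta$ with $p-u=\zeta^\epsilon$. Then
\begin{equation}\label{local}
\tilde\partial\zeta=-\frac{\partial u}{\epsilon\,\zeta^{\epsilon-1}}.
\end{equation}
If $u=\infty$, use $1/p=\zeta^\epsilon$ and set $\partial u=0$. Thus, if $\partial$ kills every special value, then $\tilde\partial$ has no poles and $dF(\partial)=0$. On $\hat X$ the kernel of $dF$ has dimension 3, so there are at least $m-3$ special values.

Let $J$ be the set of $j$ such that $A_j\ne\emptyset$ and $x_j$ is not a critical value. There are at most $2d-2$ critical values, so
\[ |J|\ge(m-3)-(2d-2)-r\ge14r-1. \]

\subsection{Exotic points}

The proof of the next lemma is an auxiliary polynomial argument of the kind used in Siegel's lemma.

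\begin{lem}\label{height}
Let $\Gamma\subset X\times\PP^1$ be an irreducible hypersurface dominating $X$, other than the sections $z_a$ with $a\in A^*$. There is at most one $j\in J$ with $h_{A^*-A_j}(\Gamma)\cdot\ell_j\le3/2$.
\end{lem}

\begin{proof}
Suppose that $i$ and $j$ are two such indices, and let $A'=A^*-A_i-A_j$. By \eqref{num},
\[ \sum_{k\ne i,j}h_{A'}(\Gamma)\cdot C_k\le3. \]
We will show that $h_{A'}(\Gamma)\cdot C_k\ge2/(7d)$ for each $k\in J-\{i,j\}$. The sum is then at least $2(14r-3)/(7r)\ge22/7$, a contradiction.

Let $C$ be the smooth completion of a component of the preimage of $C_k$ in $\Gamma$. Let $\Psi$ be the pullback of $\omega_{A'}$ to $C$, and let $\psi\ge0$ be its degree. Place the point of $\Gamma$ at infinity and one point of $A'$ at $0$. This identifies the generic affine fiber with the fiber of $\Psi$, and each $z_a$ with $a\in A'$ becomes a regular section of $\Psi$. Indeed, up to sign, $z_a$ is the value at infinity of the differential with residues $1$ at $z_a$ and $-1$ at $0$; see \cite{kap}.

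Let $\mathcal P_s=\bigoplus_{e=0}^s\Psi^e$ be the bundle of polynomial maps $\Psi\to\Psi^s$ of degree at most $s$. Its degree is $\binom{s+1}2\psi$. Write $p=f/g$ in lowest terms. The pair $(f,g)$ spans a line subbundle $\mathcal N\subset\mathcal P_d^{\oplus2}$, say of degree $-t$. Evaluating at a point of $A_k$ expresses $x_k$ as a ratio of sections of $\mathcal N^{-1}\otimes\Psi^d$. Hence
\[ \deg(x_k:C\to\PP^1)\le t+d\psi. \]

For $a\in A'-A_k$, the value $p(z_a)$ is constant on $C$. So we have a map
\[ \mathcal P_{2d-1}^{\oplus2}\to\bigoplus_{a\in A'-A_k}\Psi^{2d-1},\qquad (f_1,g_1)\mapsto\bigl(f_1(z_a)-p(z_a)\,g_1(z_a)\bigr)_a. \]
If $(f_1,g_1)$ is in the generic kernel, then $f_1g-g_1f$ has degree less than $3d$ and has at least $13r$ zeros. So $(f_1,g_1)$ is a polynomial multiple of $(f,g)$. Multiplication by a nonzero pair of polynomials is injective on every fiber, so the kernel is exactly the subbundle $\mathcal N\otimes\mathcal P_{d-1}$. The image has rank $3d$, and therefore has degree at most $3d(2d-1)\psi$. Thus
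\[ 2d(2d-1)\psi+dt-\tbinom d2\psi\le3d(2d-1)\psi. \]
This gives $t\le\frac52d\psi$, and so $\deg x_k\le\frac72d\psi$, as required.
\end{proof}

\begin{prop}\label{noexotic}
There are no exotic points.
\end{prop}

\begin{proof}
For $j\in J$, let $R_j$ be the polar divisor of $\tilde\partial_j$ relative to $A^*-A_j$. By \eqref{local}, it is bounded by the ramification divisor of $p$ and contains only exotic points. So $\deg R_j<2r$, while $\chi=|A^*-A_j|-2\ge13r$. By the uniqueness of lifts with few poles, $R_j$ depends only on the direction of $\partial_j$ in $X$, and so it is defined over $X$.

If $R_j\ne0$, then Lemma~\ref{reider}(1), applied on $\ell_j$, shows that some component $\Gamma$ of $R_j$ has
\[ h_{A^*-A_j}(\Gamma)\cdot\ell_j\le(1-4/13)^{-1}<3/2. \]
There are at most $2d-2<|J|$ possibilities for $\Gamma$. By Lemma~\ref{height}, $R_j=0$ for some $j\in J$.

For such a $j$, choose the coordinate $z$ so that three points of $A^*-A_j$ are constant. Then $\tilde\partial_j=\partial_j$, and so $\partial_jp=0$. Let $C$ be the smooth completion of a component of the preimage of a general $C_j$, and let $a\in A_j$. Along $C$ the map $p$ is constant, and
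\[ p\circ z_a=x_j:C\to\PP^1. \]
In particular, $z_a:C\to\PP^1$ is surjective. As $X\to M_{0,m}$ is unramified, the map $x_j$ is branched only over the points $x_i$ with $i\ne j$. The same then holds for $p$. Thus no critical point is exotic, and $R_j=0$ for every $j\in J$.

Suppose that a marked point $z_b$ is exotic. For $j\in J$, use a coordinate as above, so that $\partial_j$ kills all $z_a$ with $a\in A'=A^*-A_j$. If $\partial_jz_b\ne0$, then on $\ell_j$ the map $\Omega_{\Mb_{0,A'\cup\{b\}}}(\log)\to L$ is nonzero and factors through the relative log cotangent bundle $\omega_{A'}$. So $h_{A'}(z_b)\cdot\ell_j\le1$. By Lemma~\ref{height}, this happens for at most one $j\in J$.

Choose any other $j\in J$, and take $C$ and $a$ as above. Then $z_b$ is constant on $C$, and so $z_a=z_b$ at some point of $C$. Marked points do not collide over $X$, so at this point $x_j=x_i$ for some $i\ne j$. Hence $p(z_b)=x_i$. As $C_j$ was general, $z_b$ is not exotic, a contradiction.
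\end{proof}

\begin{proof}[Proof of Theorem~\ref{cover}]
Property (1) is Proposition~\ref{noexotic}. Over a Zariski open set $U\subset\hat X$, the maps $p$ form a family of branched coverings of degree $d$, branched only over the $x_i$. An isotopy of the points $x_i$ along a loop in $U$ lifts through this family, and the lifted isotopy carries the points $z_a$ along. Since $\pi_1(U)\to G$ is surjective, this is property (2).
\end{proof}

\section{Holomorphic maps of moduli spaces}\label{holosec}

It remains to prove Theorem~\ref{holo}. Let $m\ge6$, let $G$ have finite index in $\PMod(S_m)$, and let $\rho:G\to\PMod(S_n)$ be an irreducible injection. We first show that powers of Dehn twists map to multitwists, and we then use this to build an equivariant map of finite energy. We need the following theorems of Totaro \cite[Theorem 2.1]{tot} and of Daskalopoulos--Mese \cite[Corollary 1.3]{dm}.

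\begin{thm}[Totaro]\label{totaro}
Let $D_1,D_2,D_3$ be nonzero, connected, pairwise disjoint effective divisors on a smooth complex projective variety, with proportional rational cohomology classes. Then there is a map with connected fibers onto a smooth curve such that each $D_i$ is a positive rational multiple of a fiber.
\end{thm}

\begin{thm}[Daskalopoulos--Mese]\label{dmthm}
Let $M$ be a complete K\"ahler manifold of finite volume with finitely generated fundamental group. Let $\pi_1(M)\to\PMod(S_n)$ be a homomorphism whose image contains two independent pseudo-Anosov elements. Suppose that there is an equivariant map $\tilde M\to\T_n$ of finite energy for the Weil--Petersson metric. Then there is an equivariant pluriharmonic map $\tilde M\to\T_n$, and it is holomorphic or antiholomorphic if its real rank is at least 3 at some point.
\end{thm}

\begin{prop}\label{multi}
If $T_c^N\in G$, then $\rho(T_c^N)$ is a multitwist.
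\end{prop}

\begin{proof}
An \emph{axis} $\alpha$ is a subsurface $W$ of $S_n$ together with a maximal cyclic subgroup of $\PMod(W)$ generated by a pseudo-Anosov element. This cyclic group is its own normalizer, so restriction to $W$ defines a homomorphism $\phi_\alpha:\Stab(\alpha)\to\Z$. The group $\Stab(\alpha)<\PMod(S_n)$ is the centralizer of a partial pseudo-Anosov element supported on $W$. It is therefore separable, as $\PMod(S_n)$ is residually finite. By Fact~\ref{ivanov}, no nontrivial normal subgroup of a finite index subgroup of $G$ fixes an axis.

Say that $c$ \emph{carries} $\alpha$ if $\rho(T_c^N)$ fixes $\alpha$ and has nonzero image under $\phi_\alpha$. We must show that no curve carries an axis. Suppose that $c$ carries $\alpha$. Then the stabilizer of $c$ in $G$ fixes $\alpha$. Moreover:
\begin{equation}\label{disj}
\text{if $i(c,c')=0$ and $c'$ carries $g\alpha$ for some $g\in G$, then $g\alpha=\alpha$.}
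\end{equation}
Indeed, pseudo-Anosov components of commuting elements either have the same axis or have disjoint supports. The subsurfaces $W$ and $\rho(g)W$ cannot be disjoint, because their holes define the same partition of the punctures into at least four parts.

The orbit of $\alpha$ is infinite. By separability, after shrinking $G$ we may choose translates $\alpha_1,\alpha_2,\alpha_3$ of $\alpha$ under the original group that lie in distinct $G$-orbits. Let $\overline X$ be the normalization of $\Mb_{0,m}$ in $X$. Its boundary divisors correspond to the $G$-orbits of curves. Let $\Sigma_i$ be the union of the divisors of the curves that carry $\alpha_i$. By \eqref{disj}, the $\Sigma_i$ are pairwise disjoint.

Let $H_i$ be the stabilizer of $\alpha_i$ in $G$. Consider a small punctured neighborhood of a point of $\Sigma_i$. Each component of its preimage in $\T_m$ is associated with a multicurve, and its stabilizer consists of multitwists about that multicurve. By \eqref{disj}, the multicurve carries exactly one $G$-translate of $\alpha_i$. The components for which this translate is $\alpha_i$ form a single $H_i$-orbit, and their stabilizers lie in $H_i$. This gives canonical local sections of $\T_m/H_i\to X$. They glue to a section over $U_i\cap X$, for a small neighborhood $U_i$ of $\Sigma_i$. In particular, $\phi_{\alpha_i}$ defines a class in $H^1(U_i\cap X;\Z)$.

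Let $Y\to\overline X$ be a resolution, isomorphic over $X$, whose boundary has simple normal crossings. Replace each $U_i$ by its preimage. The residues of $\phi_{\alpha_i}$ form a nonzero divisor $D_i$. It is supported over $\Sigma_i$, since the meridian of any other boundary component is a multitwist about curves that do not carry $\alpha_i$. By the Gysin sequence, the class of $D_i$ in $H^2(U_i;\Q)$ is zero. So $D_i$ has degree zero on every curve in its support. Keep only one connected component of that support. Write $D_i=D_i^+-D_i^-$, with $D_i^\pm$ effective and without common components, and change the sign if necessary so that $D_i^+\ne0$.

Pair divisors on $Y$ by $(D,D')=D\cdot D'\cdot\mathcal H^{m-5}$, where $\mathcal H$ is ample. Then
\[ (D_i^+,D_i^+)=(D_i^+,D_i^-)\ge0,\qquad (D_i^+,D_j^+)=0\quad(i\ne j). \]
By the Hodge index theorem, the $D_i^+$ have square zero and proportional classes. So $D_i^+$ and $D_i^-$ are disjoint, and $D_i^-=0$ by connectedness.

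Theorem~\ref{totaro} now gives a map from $Y$ to a curve, and a general fiber $\Phi$ near $D_1$ lies in $U_1$. The image of $\pi_1(\Phi\cap X)$ in $G$ is normal, because a Zariski open subset of $X$ is a fiber bundle with fiber $\Phi\cap X$. It fixes a translate of $\alpha_1$, and so it is trivial. This contradicts Fact~\ref{liou}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{holo}]
Give $M_{0,m}$ a K\"ahler metric of Poincar\'e type, and lift it to $X$. This metric is complete, has finite volume, and dominates a smooth metric on $\Mb_{0,m}$.

The Weil--Petersson completion $\overline\T_n$ is CAT(0). Every group of commuting multitwists fixes a point of it, and a geodesic that starts in $\T_n$ stays in $\T_n$ except possibly at its other endpoint \cite{wol}.

Choose a smooth triangulation of $\Mb_{0,m}$ in which the closed boundary strata are subcomplexes. Subdivide it barycentrically and lift it to the augmented Teichm\"uller space. The group $G$ has finitely many orbits of simplices, it preserves the natural order on the vertices of each simplex, and its vertex stabilizers are groups of commuting multitwists. By Proposition~\ref{multi}, the images of these stabilizers are again such groups; here we use that a pure root of a multitwist is a multitwist. We can therefore map the vertices equivariantly to $\overline\T_n$, sending vertices in $\T_m$ into $\T_n$.

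Extend this map over each simplex by geodesic coning from its last vertex. The extension is equivariant and maps $\T_m$ into $\T_n$. It is uniformly Lipschitz on simplices, by convexity of the metric. So it has finite energy over $X$.

By Fact~\ref{ivanov} and Theorem~\ref{dmthm}, there is an equivariant pluriharmonic map $\T_m\to\T_n$. Since $\rho$ is injective, it descends to a homotopy equivalence $X\to\T_n/\rho(G)$. For $m\ge6$ we have $H^3(M_{0,m};\R)\ne0$, and hence $H^3(X;\R)\ne0$ by transfer. So some 3-form has nonzero pullback, and the map has rank at least 3 at some point. It is therefore holomorphic or antiholomorphic.
\end{proof}

\begin{thebibliography}{99}

\bibitem{acg} E. Arbarello, M. Cornalba, and P. Griffiths, \emph{Geometry of algebraic curves II}, Springer, 2011.

\bibitem{bm0} R. W. Bell and D. Margalit, Braid groups and the co-Hopfian property, \emph{J. Algebra} 303 (2006).

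\bibitem{bm} R. W. Bell and D. Margalit, Injections of Artin groups, \emph{Comment. Math. Helv.} 82 (2007).

\bibitem{bers} L. Bers, An extremal problem for quasiconformal mappings and a theorem by Thurston, \emph{Acta Math.} 141 (1978).

\bibitem{bh} J. Birman and H. Hilden, On isotopies of homeomorphisms of Riemann surfaces, \emph{Ann. of Math.} 97 (1973).

\bibitem{bog} F. Bogomolov, Holomorphic tensors and vector bundles on projective varieties, \emph{Math. USSR Izv.} 13 (1979).

\bibitem{cas} F. Castel, Geometric representations of the braid groups, \emph{Ast\'erisque} 378 (2016).

\bibitem{ckm} L. Chen, K. Kordek, and D. Margalit, Homomorphisms between braid groups, arXiv:1910.00712.

\bibitem{cs} L. Chen and N. Salter, Section problems for configurations of points on the Riemann sphere, arXiv:1807.10171.

\bibitem{cp} A. Collino and G. P. Pirola, The Griffiths infinitesimal invariant for a curve in its Jacobian, \emph{Duke Math. J.} 78 (1995).

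\bibitem{dm} G. Daskalopoulos and C. Mese, Rigidity of Teichm\"uller space, \emph{Invent. Math.} 224 (2021); arXiv:1502.03367.

\bibitem{dhms} R. De Pool, P. Huxford, D. Minahan, and J. Schillewaert, Rigidity of maps between configuration spaces, arXiv:2607.05826.

\bibitem{ga} V. Gonz\'alez-Alonso, On deformations of curves supported on rigid divisors, arXiv:1401.7466.

\bibitem{iv} N. V. Ivanov, \emph{Subgroups of Teichm\"uller modular groups}, Amer. Math. Soc., 1992.

\bibitem{kap} M. Kapranov, Veronese curves and Grothendieck--Knudsen moduli space $\overline M_{0,n}$, \emph{J. Algebraic Geom.} 2 (1993).

\bibitem{kk} T. Katayama and E. Kuno, On virtual embeddings of braid groups into mapping class groups of surfaces, arXiv:2203.14587.

\bibitem{nr} T. Napier and M. Ramachandran, The $L^2$ $\bar\partial$-method, weak Lefschetz theorems, and the topology of K\"ahler manifolds, \emph{J. Amer. Math. Soc.} 11 (1998).

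\bibitem{rei} I. Reider, Vector bundles of rank 2 and linear systems on algebraic surfaces, \emph{Ann. of Math.} 127 (1988).

\bibitem{sh} K. J. Shackleton, Combinatorial rigidity in curve complexes and mapping class groups, \emph{Pacific J. Math.} 230 (2007).

\bibitem{th} W. P. Thurston, On the geometry and dynamics of diffeomorphisms of surfaces, \emph{Bull. Amer. Math. Soc.} 19 (1988).

\bibitem{tot} B. Totaro, The topology of smooth divisors and the arithmetic of abelian varieties, \emph{Michigan Math. J.} 48 (2000).

\bibitem{wol} S. Wolpert, Geometry of the Weil--Petersson completion of Teichm\"uller space, \emph{Surveys in Differential Geometry} VIII (2003).

\end{thebibliography}

\end{document}
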